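\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HK}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\two}{\mathbf 2}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\newcommand{\elim}{e_{\mathrm{HK}}^{\infty}}
\newcommand{\rg}{r_{\mathrm{gen}}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
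\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Transcendental Limit Hilbert-Kunz Multiplicities]{Transcendental Limit Hilbert-Kunz Multiplicities and Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the question of whether the limit Hilbert-Kunz multiplicity of a ring of characteristic zero is always rational, or at least algebraic. The answer is negative. We give an explicit sextic in six variables over $\Z$ whose reduction modulo every prime has Hilbert-Kunz multiplicity $(9+12\log 2)/5$. The proof identifies the graded pieces of the Frobenius quotients with cohomology groups of line bundles on a surface of tridegree $(2,2,2)$. We also prove that the limit exists for multigraded section rings of abelian varieties over $\Q$, and deduce that every real period in the sense of Kontsevich and Zagier is a rational linear combination of limit Hilbert-Kunz multiplicities.
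\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a local or graded ring of dimension $d$ and characteristic $p>0$, and let $I$ be an ideal of finite colength. Monsky proved in 1983 \cite{Mo} that the limit
\[
\ehk(I,R)=\lim_{n\to\infty}\frac{\ell(R/I^{[p^n]})}{p^{nd}}
\]
exists. It is called the Hilbert-Kunz (HK) multiplicity of $I$, and is written $\ehk(R)$ when $I$ is the maximal ideal. Monsky suspected that it is always rational, and for a long time it was not known whether it is even algebraic; see the list of problems in \cite{Br2}.

Both questions now have negative answers. Brenner \cite{Br3} showed that irrational values occur in almost all characteristics, and explicit quadratic irrationalities in every characteristic were found in \cite{Ab} on abelian surfaces. Das, Landsittel and Pham \cite{DLP} proved that transcendental values occur over uncountable algebraically closed fields of odd characteristic. Truong \cite{Tru} gave an explicit hypersurface in characteristic two with transcendental HK multiplicity. These transcendence results use either a large ground field or a particular prime.

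One may therefore still hope for algebraic values once the dependence on $p$ is removed. For a ring $R$ of finite type over $\Z$ with reductions $R_p=R/pR$, the {\it limit Hilbert-Kunz multiplicity} is
\[
\elim(I,R)\stackrel{\mathrm{def}}{=}\lim_{p\to\infty}\ehk(IR_p,R_p),
\]
provided that this limit exists. It exists and is rational for homogeneous ideals in coordinate rings of smooth projective curves (Trivedi \cite{Tr}; see also \cite{Br1}), for diagonal hypersurfaces (Gessel and Monsky \cite{GM}), and for the simple singularities (Castillo-Rey \cite{CR}). This leaves the characteristic zero form of Monsky's problem.

{\bf Question.} \ When $\elim(I,R)$ exists, is it a rational number? Is it at least algebraic?

Our main result gives a negative answer, with a hypersurface and its homogeneous maximal ideal.

\noindent{\bf Corollary~\ref{maincor}.}
{\em Let $R=\Z[x_1,y_1,x_2,y_2,x_3,y_3]/(f)$, where
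\[
f=(x_1x_2x_3)^2+(y_1y_2y_3)^2+\prod_{1\le i<j\le 3}(x_iy_j+x_jy_i).
\]
Then for every prime $p$
\[
\ehk(R_p)=\elim(R)=\frac{9+12\log 2}{5}.
\]}

In particular a single polynomial gives a transcendental HK multiplicity, in closed form, over every prime field. Our second result shows that logarithms are only one instance. Recall that a {\it real period} is the value of an absolutely convergent integral of a rational function over a semialgebraic set, both defined over $\Q$ \cite{KZ}.

\noindent{\bf Theorem~\ref{periods}.}
{\em Every real period is a $\Q$-linear combination of limit HK multiplicities $\elim(T)$ of graded domains $T$ of finite type over $\Z$.}

The idea of obtaining irrational asymptotic invariants from an irrational nef cone is due to Cutkosky \cite{Cu}, and Brenner \cite{Br3} brought it to HK theory using K3 surfaces. K\"uronya, Lozovanu and Maclean \cite{KLM} obtained transcendental volumes of divisors by integrating over part of a round nef cone. Our logarithm arises from an integral of the same kind. The additional point is that, for forms of tridegree $(2,2,2)$, this integral is the whole HK multiplicity, with no unknown contribution from syzygy bundles. The existence of $\elim$ in general is not addressed here.

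Section~\ref{background} fixes notation and recalls the tools we use. Section~\ref{lemmas} determines the cohomology of line bundles on surfaces of tridegree $(2,2,2)$ and relates it to bracket powers. The corollary above is deduced in Section~\ref{main}.

Section~\ref{abelian} treats section rings of abelian varieties. We show there that $\elim$ exists and can be computed from any fixed Frobenius power, as Brenner, Li and Miller \cite{BLM} showed for curves (see \cite{Sm} for the comparison of the two limits in general). We then prove Theorem~\ref{periods}.

A word on asymptotic notation: in Section~\ref{main} the constants implied by $O(-)$ are absolute. In Section~\ref{abelian} they may depend on the data fixed in characteristic zero, but not on $p$ or on $q=p^n$.

\section{Preliminaries}
\label{background}

Apart from the notation, the material of this section is needed only in Section~\ref{abelian}.

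{\bf Set-up and notation}

For $u,v\in\Z^k$, the relations $u\le v$ and $u<v$ are required to hold in each coordinate. We write $|u|=u_1+\dots+u_k$, $\one=(1,\dots,1)$ and $\two=(2,\dots,2)$. The standard basis is $\epsilon_1,\dots,\epsilon_k$.

Let $\Lambda$ be obtained from $\Z$ by inverting finitely many primes. Let $R$ be a finitely generated graded domain with $R_0=\Lambda$ such that almost all $R_p$ are domains of dimension $d>0$, and put $\m=R_+$. We call a graded $R$-module $M$ {\it small} if it is generated by finitely many elements of degree zero and killed by a power of $\m$. For $q=p^n$, the Frobenius pullback $F^{n*}M_p$ of $M_p=M/pM$ is obtained by raising the entries of a presentation matrix to the $q$th power. Set
\[
\ehk(M_p)=\lim_{n\to\infty}\frac{\ell(F^{n*}M_p)}{q^d},
\qquad
\elim(M)=\lim_{p\to\infty}\ehk(M_p).
\]
For $M=R/I$ these are the multiplicities of $I$. Brenner \cite{Br3} showed how to pass from modules to maximal ideals. We repeat his argument to see that it works over $\Lambda$. It also reduces the existence of $\ehk(M_p)$ to Monsky's theorem.

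\begin{lemma}[Brenner]
\label{reduction}
Let $M$ be small, possibly zero, and let $J\subseteq\m$ be a homogeneous ideal that kills $M$ and contains a power of $\m$. There is a graded domain $T$, finitely generated over $T_0=\Lambda$, such that for almost all $p$
\[
\ehk(T_p)=\ehk(JR_p,R_p)+\ehk(M_p).
\]
\end{lemma}

\begin{proof}
Let $(a_{ij})$ be a homogeneous presentation matrix of $M$ with $c$ rows. In $R'=R[t_1,\dots,t_c]$, let $I$ be generated by $J$, the products $t_it_j$ and the forms $\sum_i a_{ij}t_i$. The ring $R'_p$ is free of rank $q^c$ over $R_p[t_1^q,\dots,t_c^q]$. The ideal $(IR'_p)^{[q]}$ is extended from an ideal of this subring with quotient $R_p/(JR_p)^{[q]}\oplus F^{n*}M_p$. Hence $\ehk(IR'_p,R'_p)$ is the right side of the formula.

Let $T=\Lambda+I$. Since $R'/T$ is a finite $\Lambda$-module, $T$ is finitely generated by the Artin-Tate lemma. For almost all $p$, the ring $T_p$ is a subring of finite codimension in $R'_p$ whose maximal ideal is $IR'_p$. Thus $\ehk(T_p)=\ehk(IR'_p,R'_p)$.
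\end{proof}

{\bf Line bundles on abelian varieties}

Let $X$ be an abelian variety of dimension $g$ over an algebraically closed field. An ample line bundle $L$ on $X$ has no higher cohomology, and $h^0(L)=(L^g)/g!>0$.

Suppose that $X=E^g$ for an elliptic curve $E$. Each $v\in\Z^g$ defines a homomorphism $v\colon X\to E$. The matrices $vv^T$, with $v=\epsilon_i$ or $v=\epsilon_i+\epsilon_j$ for $i<j$, are a basis of the group of symmetric integer matrices. Sending them to $v^*\OO_E(0)$ defines a homomorphism $Q\mapsto L_Q$ to $\Pic X$. The divisors $v_1^*(0),\dots,v_g^*(0)$ have intersection number $\det(v_1,\dots,v_g)^2$, so $\chi(L_Q)=\det Q$ by Riemann-Roch and the Cauchy-Binet formula. Call the number of negative eigenvalues of $Q$ its {\it index}. Mumford's vanishing and index theorems \cite[\S16]{Mum} give, in every characteristic and whenever $\det Q\ne0$,
\begin{equation}
\label{index}
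h^i(L_Q)=
\begin{cases}
|\det Q| & \text{if $i$ is the index of $Q$,}\\
0 & \text{otherwise.}
\end{cases}
\end{equation}
In particular $L_Q$ is ample when $Q$ is positive definite.

Now let $X$ be arbitrary. For a map $\psi\colon\F\to\G$ of vector bundles, let $r(\psi)$ be the rank of $H^0(\psi)$. If a line bundle $B$ has a nonzero section, then multiplication by this section embeds $H^0(\psi)$ in $H^0(\psi\otimes B)$, and so
\begin{equation}
\label{twist}
0\le r(\psi\otimes B)-r(\psi)\le h^0(\F\otimes B)-h^0(\F).
\end{equation}
When $\F$ and $\G$ are direct sums of ample line bundles, put
\[
\rg(\psi)\stackrel{\mathrm{def}}{=}\max_{\alpha\in\Pic^0X}r(\psi\otimes\alpha).
\]
This is the generic rank of the induced map $\widehat\F\to\widehat\G$ of Fourier-Mukai transforms, which are vector bundles on the dual abelian variety. For any isogeny $\mu$, separable or not, there is a functorial isomorphism $\widehat{\mu^*\F}\cong\hat\mu_*\widehat\F$ \cite[(3.4)]{Muk}. As $\deg\hat\mu=\deg\mu$, we get
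\begin{equation}
\label{isogeny}
\rg(\mu^*\psi)=\deg\mu\cdot\rg(\psi).
\end{equation}

\section{Cohomological Lemmas for Surfaces}
\label{lemmas}

In this section we prove the vanishing results on which the main theorem rests. The ground field $K$ is arbitrary.

{\bf Notation}

Let $S=K[x_1,y_1,x_2,y_2,x_3,y_3]$, graded by $\deg x_i=\deg y_i=\epsilon_i\in\Z^3$, and let $\PP=\PP^1\times\PP^1\times\PP^1$. We call a form $f\in S$ of degree $\two$ {\it admissible} if, for each $i$, the coefficients of $x_i^2$, $x_iy_i$ and $y_i^2$ in $f$ have no common zero in $\PP^1\times\PP^1$ over $\overline K$.

Fix such an $f$ and let $Y\subset\PP$ be its zero scheme. The three projections $Y\to\PP^1\times\PP^1$ are finite and flat of degree $2$, and $\omega_Y\cong\OO_Y$ by adjunction. We do not assume that $Y$ is smooth. For $m\in\Z^3$ there is an exact sequence
\begin{equation}
\label{sequence}
0\lra\OO_\PP(m-\two)\overset{f}{\lra}\OO_\PP(m)\lra\OO_Y(m)\lra0.
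\end{equation}
With
\[
\sigma(m)\stackrel{\mathrm{def}}{=}m_1m_2+m_1m_3+m_2m_3
\]
it gives
\begin{equation}
\label{euler}
\chi(\OO_Y(m))=\prod_i(m_i+1)-\prod_i(m_i-1)=2\sigma(m)+2.
\end{equation}

{\bf Vanishing lemmas}

For smooth $Y$, our first lemma expresses the well-known action of the covering involutions on the Picard group; see for instance \cite{CO}. We give a proof that needs no assumption on the singularities or the characteristic.

\begin{lemma}
\label{reflect}
Let $m=(a,b,-c)$ with $c\ge1$, and put $m'=(a-2c,b-2c,c)$. Then $\sigma(m')=\sigma(m)$, $|m'|=|m|-2c$, and for all $i$
\[
h^i(\OO_Y(m))=h^i(\OO_Y(m')).
\]
The same holds after any permutation of the coordinates.
\end{lemma}

\begin{proof}
The first two equalities are direct computations. Let $\pi$ be the projection of $Y$ to the first two factors, and let $\E_j=\pi_*\OO_Y(0,0,j)$, a bundle of rank $2$. Pushing (\ref{sequence}) forward gives
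\[
0\lra\OO(-2,-2)^{c-1}\lra\OO^{c+1}\lra\E_c\lra0,
\]
so $\det\E_c=\OO(2c-2,2c-2)$. The relative dualizing sheaf of $\pi$ is $\OO_Y(2,2,0)$. By duality for $\pi$, and because the rank is $2$,
\[
\E_{-c}(2,2)\cong\E_c^\vee\cong\E_c\otimes(\det\E_c)^{-1}.
\]
Thus $\E_{-c}(a,b)\cong\E_c(a-2c,b-2c)$. Since $\pi$ is finite, the lemma follows on taking cohomology.
\end{proof}

\begin{lemma}
\label{vanishing}
Let $m\in\Z^3$.

(i) If $\sigma(m)>0$ and $|m|>0$, then $H^1(\OO_Y(m))=H^2(\OO_Y(m))=0$.

(ii) If $\sigma(m)<0$, then $H^0(\OO_Y(m))=0$.
\end{lemma}

Note that $\sigma(m)>0$ forces $|m|\neq0$, because $|m|^2=\sum m_i^2+2\sigma(m)$. Applying the lemma to $m$ and $-m$ and using Serre duality, we obtain the following.

\begin{cor}
\label{pure}
If $\sigma(m)\ne0$, then $H^i(\OO_Y(m))\neq0$ for at most one $i$.
\end{cor}

\begin{proof}[Proof of Lemma~\ref{vanishing}]
(i) We use induction on $|m|$. If no coordinate of $m$ is negative, then at most one is zero, since $\sigma(m)>0$. By the K\"unneth formula, $H^i(\OO_\PP(m))$ and $H^{i+1}(\OO_\PP(m-\two))$ vanish for $i\ge1$, and (\ref{sequence}) gives the result.

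Two coordinates cannot be negative: if $m=(a,-b,-c)$ with $b,c>0$, then $a>b+c$ and $\sigma(m)=bc-a(b+c)<0$. So we may assume that $m=(a,b,-c)$ with $a,b\ge0$ and $c>0$. From
\[
c(a+b)<ab\le\frac{(a+b)^2}{4}
\]
we get $a+b>4c$. Hence $0<|m'|<|m|$, and we conclude by Lemma~\ref{reflect} and induction.

(ii) If two coordinates of a vector $m$ are negative, then $H^0(\OO_\PP(m))$ and $H^1(\OO_\PP(m-\two))$ vanish by the K\"unneth formula, so $H^0(\OO_Y(m))=0$. A counterexample to (ii) therefore has exactly one negative coordinate, say $m=(a,b,-c)$ with $a,b\ge 0$. By Lemma~\ref{reflect}, $m'$ is also a counterexample. Thus $a\ge2c$ or $b\ge2c$, and $|m|>0$. We have shown that every counterexample has $|m|>0$ and produces another one with smaller $|m|$. This is impossible.
\end{proof}

{\bf Bracket powers}

Let $q$ be any positive integer and set
\[
C=S/(x_1^q,y_1^q,x_2^q,y_2^q,x_3^q,y_3^q).
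\]
Let $D_q$ be the set of $m\in\Z^3$ all of whose coordinates lie in $[2-q,-2]\cup[2,q-2]$. For $m\in D_q$, let $j(m)$ be the number of negative coordinates, and let $\overline m$ be obtained from $m$ by adding $2q$ to each negative coordinate.

\begin{lemma}
\label{pieces}
If $m\in D_q$ and $\sigma(m)\ne0$, then
\[
\dim_K(C/fC)_{\overline m}=\max\bigl\{0,\ (-1)^{j(m)}(2\sigma(m)+2)\bigr\}.
\]
\end{lemma}

\begin{proof}
First consider one pair of variables. The quotient map
\[
\bigoplus_tH^0(\PP^1,\OO(t))=K[x,y]\lra K[x,y]/(x^q,y^q)
\]
is bijective in degrees less than $q$. The module $\bigoplus_tH^1(\PP^1,\OO(t))$ has a basis of monomials $x^{-a}y^{-b}$ with $a,b\ge1$, and
\[
K[x,y]/(x^q,y^q)\lra\bigoplus_tH^1(\PP^1,\OO(t)),\qquad h\longmapsto\frac{h}{x^qy^q},
\]
is an injection of degree $-2q$. Its image is spanned by the monomials with $a,b\le q$, so it contains $H^1(\PP^1,\OO(t))$ for $t\ge-q-1$. Both maps are $K[x,y]$-linear.

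Use the first map for the $i$th pair of variables if $m_i>0$, and the second if $m_i<0$. With $j=j(m)$, the K\"unneth formula identifies $f\colon C_{\overline m-\two}\to C_{\overline m}$ with the middle map of the exact sequence
\[
H^{j-1}(\OO_Y(m))\to H^j(\OO_\PP(m-\two))\overset{f}{\to}H^j(\OO_\PP(m))\to H^j(\OO_Y(m)).
\]
By Corollary~\ref{pure}, this map is injective or surjective. The two line bundles on $\PP$ have cohomology only in degree $j$. So by (\ref{euler}), the dimension of the target minus that of the source is $(-1)^j(2\sigma(m)+2)$.
\end{proof}

\section{Main Result}
\label{main}

It remains to add up the dimensions found in Lemma~\ref{pieces}. The sum will be a Riemann sum for the following integral.

\begin{lemma}
\label{integral}
\[
\int_{[-1,1]^3}|\sigma(z)|\,dz=\frac{9+12\log2}{5}
\]
\end{lemma}

\begin{proof}
Cut the cube into the six pyramids over its faces. They contribute equally. Writing $z=t(a,b,1)$ on one of them, and then $u=a+1$ and $v=b+1$, we find that the integral is
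\[
6\int_0^1t^4\,dt\int_{[-1,1]^2}|ab+a+b|\,da\,db=\frac65\int_{[0,2]^2}|uv-1|\,du\,dv.
\]
The integral of $uv-1$ over $[0,2]^2$ is zero. Hence
\[
\int_{[0,2]^2}|uv-1|\,du\,dv
=2\int_{1/2}^2\int_{1/u}^2(uv-1)\,dv\,du
=\int_{1/2}^2\frac{(2u-1)^2}{u}\,du,
\]
which equals $\frac32+2\log2$.
\end{proof}

We can now determine the colengths.

\begin{theorem}
\label{mainthm}
Let $K$ be any field and let $f\in S$ be an admissible form. For all positive integers $q$,
\[
\dim_K\frac{S}{(f,x_1^q,y_1^q,x_2^q,y_2^q,x_3^q,y_3^q)}=\frac{9+12\log2}{5}\,q^5+O(q^4).
\]
\end{theorem}

\begin{proof}
The ring $C/fC$ lives in degrees in $[0,2q-2]^3$. In each of these degrees its dimension is at most that of $S/fS$, which is $O(q^2)$. We may therefore ignore any $O(q^2)$ degrees. All but $O(q^2)$ of the degrees have the form $\overline m$ for a unique $m\in D_q$ with $\sigma(m)\ne0$.

The set of these $m$ is stable under $m\mapsto-m$, and $j(-m)=3-j(m)$. By Lemma~\ref{pieces}, the vectors $m$ and $-m$ together contribute $|2\sigma(m)+2|$. Thus
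\[
\dim_KC/fC=\sum_{m\in D_q}|\sigma(m)+1|+O(q^4)
=q^5\int_{[-1,1]^3}|\sigma(z)|\,dz+O(q^4),
\]
where the last step uses that $|\sigma|$ is homogeneous of degree $2$ and Lipschitz on the cube. Lemma~\ref{integral} completes the proof.
\end{proof}

To answer the question of the introduction, we need only a form over $\Z$ that stays admissible modulo every prime.

\begin{cor}
\label{maincor}
Let $R=\Z[x_1,y_1,x_2,y_2,x_3,y_3]/(f)$, where
\[
f=(x_1x_2x_3)^2+(y_1y_2y_3)^2+\prod_{1\le i<j\le 3}(x_iy_j+x_jy_i).
\]
Then for every prime $p$
\[
\ehk(R_p)=\elim(R)=\frac{9+12\log 2}{5}.
\]
In particular, $\elim(R)$ exists and is transcendental.
\end{cor}

\begin{proof}
Put $u=x_1x_2$, $v=x_1y_2+x_2y_1$ and $w=y_1y_2$. Then
\[
f=(u^2+vw)\,x_3^2+v^2\,x_3y_3+(w^2+uv)\,y_3^2.
\]
Over any field, a common zero of the three coefficients has $v=0$, and then $u=w=0$. This cannot happen at a point of $\PP^1\times\PP^1$, since $u,v,w$ are the coefficients of the nonzero polynomial $(x_1t+y_1)(x_2t+y_2)$. As $f$ is symmetric in the indices $1,2,3$, it is admissible over every field. Now apply Theorem~\ref{mainthm} with $q=p^n$. The number $\log2$ is transcendental by the Hermite-Lindemann theorem.
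\end{proof}

\begin{remark}
For every $p$, the Hilbert-Kunz series $H(z)=\sum_n\ell(R_p/\m^{[p^n]})z^n$ of this ring is transcendental over $\Q(z)$. Indeed, $(1-p^5z)H(z)$ tends to $\ehk(R_p)$ as $z$ increases to $p^{-5}$, and for an algebraic series this limit would be an algebraic number.
\end{remark}

\section{Abelian varieties}
\label{abelian}

Let $X$ be an abelian scheme over $\Lambda$ of relative dimension $g\geq 1$, and let $A_1,\dots,A_k$ be ample line bundles on $X$, with repetitions allowed. Write $A^m=\bigotimes_jA_j^{m_j}$ and consider the $\Z^k$-graded ring
\[
R(A_1,\dots,A_k)=\bigoplus_{m\in\N^k}H^0(X,A^m).
\]
It is a finitely generated domain. Its reduction mod $p$ is the corresponding ring for $X_p$, a domain of dimension $g+k$. Graded by total degree, it satisfies the assumptions of Section~\ref{background}.

{\bf Existence of the limit}

The next lemma uses the method behind the continuous rank functions of Barja, Pardini and Stoppino \cite{BPS} and of Jiang and Pareschi \cite{JP}. We apply it to the Frobenius morphism of $X_p$, which is an isogeny of degree $p^g$.

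\begin{lemma}
\label{ranks}
Let $\varphi$ be a map on $X$ between finite direct sums of line bundles $A^b$ with $b\in\N^k$. Then
\[
\frac1{q^{g+k}}\sum_{0\le u<q\one}r(F^{n*}\varphi\otimes A^u),
\]
computed on $X_p$, converges as $p\to\infty$. The limit is independent of $n\ge1$, and the convergence is uniform in $n$.
\end{lemma}

\begin{proof}
Let $\bigoplus_jA^{b_j}$ be the source of $\varphi$. Let $\eta$ be the polynomial with $\eta(z)=\sum_j\chi(A^{b_j+z})$ for $z\in\Z^k$, computed on any fiber of $X$.

Fix an integer $t\ge1$, and let $[t]$ be multiplication by $t$ on $X$. For $\one\le w\le t^2\one$ put
\[
\rho(w)=t^{-2g}\,\rg([t]^*\varphi\otimes A^w),
\]
computed in characteristic zero. These finitely many generic ranks belong to maps of vector bundles on the dual abelian scheme. So there is $p_0(t)$ such that they are the same in every characteristic $p\ge p_0(t)$. Take such a prime, and write $\psi=F^{n*}\varphi$.

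Given $0\le u<q\one$, put $u'=u+\one$ and $w=\lceil t^2u'/q\rceil$. Apply (\ref{twist}) with $B=A^{\one}\otimes\alpha$ for a general $\alpha\in\Pic^0$. By Riemann-Roch,
\[
0\le\rg(\psi\otimes A^{u'})-r(\psi\otimes A^u)\le q^g\bigl(\eta(u'/q)-\eta(u/q)\bigr).
\]
Next, (\ref{isogeny}) for the commuting isogenies $[t]$ and $F^n$ gives
\begin{align*}
\rg(\psi\otimes A^{u'})&=t^{-2g}\,\rg([t]^*\psi\otimes A^{t^2u'}),\\
q^g\rho(w)&=t^{-2g}\,\rg([t]^*\psi\otimes A^{qw}).
\end{align*}
Here we used that $[t]^*A^{u'}$ and $A^{t^2u'}$ differ by an element of $\Pic^0$. Since $qw\ge t^2u'$, a second application of (\ref{twist}) yields
\[
0\le q^g\rho(w)-\rg(\psi\otimes A^{u'})\le q^g\bigl(\eta(w/t^2)-\eta(u'/q)\bigr).
\]
The polynomial $\eta$ is Lipschitz on $[0,1]^k$. Therefore
\[
q^{-g}\,r(\psi\otimes A^u)=\rho(w)+O(t^{-2}+q^{-1}),
\]
with a constant independent of $t$.

Each $w$ arises from $(q/t^2+O(1))^k$ vectors $u$. Hence, for all $n$ and all $p$ large in terms of $t$, the expression in the lemma is within $O(t^{-2})$ of the number $t^{-2k}\sum_w\rho(w)$. This number depends on neither $p$ nor $n$. As $t$ is arbitrary, the Cauchy criterion finishes the proof.
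\end{proof}

\begin{theorem}
\label{exists}
Let $M$ be a small $\Z^k$-graded module over $R=R(A_1,\dots,A_k)$. Then $\elim(M)$ exists, and for every fixed $n\ge1$
\[
\elim(M)=\lim_{p\to\infty}\frac{\ell(F^{n*}M_p)}{p^{n(g+k)}}.
\]
\end{theorem}

\begin{proof}
Choose a presentation $\bigoplus_jR(-b_j)\to R^c\to M\to0$ with $b_j\in\N^k$. For $a\in\N^k$ it induces a map
\[
\varphi_a\colon\bigoplus_{b_j\le a}A^{a-b_j}\lra(A^a)^{\oplus c}.
\]
If $0\le u<q\one$, then $qa+u\ge qb_j$ if and only if $a\ge b_j$. So the piece of $F^{n*}M_p$ of degree $qa+u$ is the cokernel of $H^0(F^{n*}\varphi_a\otimes A^u)$.

If $\m^eM=0$, then the $eq$th powers of a fixed finite set of homogeneous algebra generators of $R$ kill $F^{n*}M_p$. Thus only a finite set of $a$, independent of $p$ and $n$, can contribute. Apply Lemma~\ref{ranks} to each $\varphi_a$ and to the identity of its target. It follows that $\ell(F^{n*}M_p)/q^{g+k}$ converges as $p\to\infty$, uniformly in $n$, to a limit independent of $n$. By the uniformity, $\ehk(M_p)$ has the same limit.
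\end{proof}

{\bf Integrals of determinants}

Let $\HK\subset\RR$ be the $\Q$-vector space spanned by the numbers $\elim(T)$. Here $T$ runs over the graded domains, finitely generated over some $T_0=\Lambda$, for which this limit exists. The space $\HK$ contains every number $\elim(M)$ in Theorem~\ref{exists}: apply Lemma~\ref{reduction} to $M$ and to the zero module, with $J$ a large power of $\m$.

The ranks that make up $\elim(M)$ are mostly unknown. We now cancel all but a chosen one by taking a difference.

\begin{lemma}
\label{window}
Let $\varphi\colon\OO_X^{\oplus b}\to(A^a)^{\oplus c}$ be a map, with $a\in\N^k$. For $\nu'\le\nu$ in $\N^k$, the limit
\[
\lim_{p\to\infty}\frac1{p^{g+2k}}\sum_{p\nu'\le u<p\nu}\ \sum_{0\le v<p\one}r(F^*\varphi\otimes A^{u+v})
\]
exists and belongs to $\HK$.
\end{lemma}

\begin{proof}
By inclusion-exclusion we may assume that $\nu'=0$ and $\nu\ge\one$. Multiplying $\varphi$ by a nonzero section of some $A^{a'}$ does not change the ranks for almost all $p$. So we may also assume that $a\ge\nu+\one$.

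Let $R=R(A_1,\dots,A_k,A_1,\dots,A_k)$, whose piece of degree $(u,v)\in\N^k\times\N^k$ is $H^0(A^{u+v})$. For each $\gamma=(\gamma',\gamma'')\in\N^k\times\N^k$ with $\gamma'+\gamma''=a$, the matrix $\varphi$ defines a map $R(-\gamma)^b\to R^c$. Let $N_\gamma$ be its image. Put $\delta=(\one,a-\one)$ and
\[
\Gamma=\{\delta+\nu_j(\epsilon_j,-\epsilon_j),\ \ \delta-(\epsilon_j,-\epsilon_j)\ :\ 1\le j\le k\}\subset\N^k\times\N^k.
\]
Let $J$ be the ideal of elements of total degree at least $|a|+|\nu|+k$, and define small modules
\[
M=R^c\Big/\Bigl(JR^c+\sum_{\gamma\in\Gamma}N_\gamma\Bigr),
\qquad
M'=R^c\Big/\Bigl(JR^c+N_\delta+\sum_{\gamma\in\Gamma}N_\gamma\Bigr).
\]

In degree $m=(m',m'')$, the submodule $N_\gamma^{[p]}\subseteq R_p^c$ is zero unless $m\ge p\gamma$. In that case it is the image of $H^0(F^*\varphi\otimes A^{m'+m''-pa})$, which does not depend on $\gamma$. Hence $F^*M_p$ and $F^*M'_p$ can differ only in the degrees $m\ge p\delta$ such that $m\not\ge p\gamma$ for all $\gamma\in\Gamma$. These are exactly the degrees $p\delta+(u,v)$ with $0\le u<p\nu$ and $0\le v<p\one$.

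In such a degree $J^{[p]}$ is zero, so the two dimensions differ by $r(F^*\varphi\otimes A^{u+v})$. The double sum in the lemma is therefore $\ell(F^*M_p)-\ell(F^*M'_p)$. By Theorem~\ref{exists} with $n=1$, the limit is $\elim(M)-\elim(M')$.
\end{proof}

\begin{prop}
\label{determinant}
Let $Q(z)=Q_0+z_1Q_1+\dots+z_kQ_k$, where the $Q_j$ are symmetric rational matrices and $Q_1,\dots,Q_k$ are positive definite. Fix $i\ge 0$, and suppose that
\[
\Omega=\{z\in\RR_{\ge0}^k: Q(z)\text{ is nonsingular of index }i\}
\]
is contained in $[1,e]^k$ for some integer $e\geq 1$. Then $\int_\Omega\det Q(z)\,dz\in\HK$.
\end{prop}

\begin{proof}
We may scale $Q$ so that the $Q_j$ are integer matrices, say of size $g$. Choose $\Lambda$ and an elliptic curve $E$ over $\Lambda$. Let $X=E^g$, $L=L_{Q_0}$ and $A_j=L_{Q_j}$. Resolving $L^{-1}$ by sums of negative powers of $A^{\one}$ and dualizing, we get a locally split exact sequence
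\[
0\lra L\lra\G^0\overset{d^0}{\lra}\G^1\overset{d^1}{\lra}\cdots
\]
in which $\G^j$ is a sum of copies of $A^{a_j}$ and $\one\le a_0\le a_1\le\cdots$. It stays exact after reduction mod $p$ and Frobenius pullback. For $m\in\N^k$, the bundles $F^*\G^j\otimes A^m$ have no higher cohomology. So, with $d^{-1}=0$,
\[
h^i(L^p\otimes A^m)=h^0(F^*\G^i\otimes A^m)-r(F^*d^i\otimes A^m)-r(F^*d^{i-1}\otimes A^m).
\]
Each nonzero term on the right has the form $r(F^*\varphi\otimes A^{pa_j+m})$, where $\varphi$ is $d^j\otimes A^{-a_j}$ or the identity of a trivial bundle. By Lemma~\ref{window},
\[
\lim_{p\to\infty}\frac1{p^{g+2k}}\sum_{0\le u<pe\one}\ \sum_{0\le v<p\one}h^i(L^p\otimes A^{u+v})\ \in\ \HK.
\]

Let $\theta$ be the continuous function on $\RR_{\ge0}^k$ that equals $|\det Q|$ on $\Omega$ and zero elsewhere. Since $L^p\otimes A^m=L_{pQ(m/p)}$, formula (\ref{index}) gives $h^i(L^p\otimes A^m)=p^g\theta(m/p)$ whenever $\det Q(m/p)\ne0$. The polynomial $\det Q$ is nonzero, so only $O(p^{2k-1})$ pairs $(u,v)$ are left out. Each of them contributes at most $h^0(F^*\G^i\otimes A^{u+v})=O(p^g)$. The limit is therefore
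\[
\int_{[0,1]^k}\int_{[0,e]^k}\theta(u+v)\,du\,dv.
\]
As $\Omega\subseteq[1,e]^k$, the inner integral equals $(-1)^i\int_\Omega\det Q$ for every $v$.
\end{proof}

{\bf Periods}

Proposition~\ref{determinant} restricts both the integrand and the domain. The restriction on the integrand is removed by a standard use of the Bernstein-Sato polynomial.

\begin{lemma}
\label{bernstein}
Let $\Omega\subset\RR^k$ be a bounded open set, and let $P\in\Q[z]$ be positive on $\Omega$ and zero on its boundary. For every $w\in\Q[z]$ there is $w'\in\Q[z]$ with $\int_\Omega w=\int_\Omega Pw'$.
\end{lemma}

\begin{proof}
There is an identity $b(\lambda)P^\lambda=D(\lambda)P^{\lambda+1}$, where $D(\lambda)$ is a differential operator with coefficients in $\Q[z,\lambda]$ and $b\in\Q[\lambda]$ is the Bernstein-Sato polynomial. The roots of $b$ are negative \cite{Ka}, so $b(0)\neq0$. For $\lambda$ large, the extension of $P^{\lambda+1}|_\Omega$ by zero has compact support and as many continuous derivatives as we wish. Integration by parts gives
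\[
b(\lambda)\int_\Omega P^\lambda w=\int_\Omega P^{\lambda+1}\,D(\lambda)^*w,
\]
where $D(\lambda)^*$ is the formal adjoint. Both sides are analytic for $\lambda>0$ and continuous at $\lambda=0$. So we may take $w'=D(0)^*w/b(0)$.
\end{proof}

By a {\it pencil} we mean a symmetric matrix whose entries are rational polynomials of degree at most one.

\begin{lemma}
\label{chambers}
Let $G_1,\dots,G_l$ be pencils on $\RR^k$ whose derivatives along some common direction are positive definite. Fix $i_1,\dots,i_l$, and suppose that
\[
\Omega=\{z\in\RR^k: G_j(z)\text{ is nonsingular of index }i_j\text{ for all }j\}
\]
is bounded. Then $\int_\Omega w\in\HK$ for every $w\in\Q[z]$.
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is nonempty. The directions as in the hypothesis form a nonempty open set, which contains a basis of $\Q^k$. After a rational affine change of coordinates, all $\partial G_j/\partial z_h$ are positive definite and $\Omega\subset[1,\infty)^k$.

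Choose an even integer $\beta$ larger than the size of every $G_j$. Let $Q$ be the block diagonal pencil with $\beta^j$ copies of $G_j$ for each $j$. By uniqueness of expansions in base $\beta$, the set $\Omega$ is exactly where $Q$ is nonsingular of index $\sum_j\beta^ji_j$. The polynomial $\det Q$ is positive on $\Omega$ and zero on its boundary. By Lemma~\ref{bernstein}, it suffices to treat $\int_\Omega w'\det Q$ for $w'\in\Q[z]$.

The forms $\lambda_h=z_h+(z_1+\dots+z_k)$ generate $\Q[z]$, so we may assume that $w'=\lambda_{h_1}\cdots\lambda_{h_s}$. Then $w'\det Q$ is the determinant of $Q\oplus\diag(\lambda_{h_1},\dots,\lambda_{h_s})$. All coefficients of the $\lambda_h$ are positive. Hence Proposition~\ref{determinant} applies to this pencil, with the same set $\Omega$.
\end{proof}

To reach arbitrary domains we use symmetric determinantal representations, which go back to Helton, McCullough and Vinnikov \cite{HMV}. Over $\Q$ one can argue as follows. A monomial $x_{h_1}\cdots x_{h_s}$ is the upper right entry of the inverse of the unipotent bidiagonal matrix with superdiagonal $-x_{h_1},\dots,-x_{h_s}$. Taking block sums, we can write any $P\in\Q[x]$ as $b^TU^{-1}c$, where $b,c$ are rational vectors and $U$ is unipotent triangular with entries of degree at most one. Then
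\begin{equation}
\label{representation}
\det\begin{pmatrix}0&U&c\\U^T&0&b\\c^T&b^T&0\end{pmatrix}=\pm2P.
\end{equation}

\begin{theorem}
\label{periods}
Every real period is a $\Q$-linear combination of limit HK multiplicities $\elim(T)$ of graded domains $T$ of finite type over $\Z$.
\end{theorem}

\begin{proof}
By Yoshinaga \cite{Yo} and Viu-Sos \cite{VS}, every real period is a $\Q$-linear combination of volumes of bounded semialgebraic sets defined over $\Q$. Up to a set of measure zero, such a set is a finite disjoint union of bounded sets
\[
W=\{x\in\RR^k:P_1(x)>0,\dots,P_l(x)>0\},\qquad P_j\in\Q[x].
\]
So it suffices to show that $\vol W\in\HK$.

We may assume that the $P_j$ include the polynomials $e\pm x_h$ for a large integer $e$. Write $P_j=\kappa_j\det G_j$ with $G_j$ a pencil and $\kappa_j\in\Q^\times$. For the polynomials $e\pm x_h$ take $G_j=(P_j)$, and for the others use (\ref{representation}). With one more variable $s$, put
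\[
\widetilde P_j(x,s)=\kappa_j\det(G_j(x)+s\cdot\mathrm{Id}),
\qquad
P=(1-s)\prod_j\widetilde P_j,
\]
and
\[
\Omega=\{(x,s):0<s<1,\ \widetilde P_j(x,s)>0\text{ for all }j\}.
\]
The set $\Omega$ is bounded. The index of a nonsingular symmetric matrix determines the sign of its determinant. So $\Omega$ is a finite disjoint union of sets as in Lemma~\ref{chambers}, for the pencils $G_j+s\cdot\mathrm{Id}$, $(s)$ and $(s-1)$ and the direction of $s$. Consequently the integral over $\Omega$ of any polynomial in $\Q[x,s]$ lies in $\HK$.

By Lemma~\ref{bernstein}, there is $w\in\Q[x]$ with $\vol W=\int_WP(x,0)w(x)\,dx$. For fixed $x$, the slice of $\Omega$ over $x$ is a finite union of intervals. The polynomial $P$ vanishes at all their endpoints, with one exception: the left endpoint $s=0$ when $x\in W$. Integrating first in $s$, we obtain
\[
\vol W=-\int_\Omega w\,\frac{\partial P}{\partial s}\,dx\,ds\ \in\ \HK.\qedhere
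\]
\end{proof}

\begin{remark}
The space $\HK$ thus contains all real algebraic numbers, $\pi$, the logarithms of all primes, and the values $\zeta(2),\zeta(3),\dots$ of the Riemann zeta function. The proof takes differences in Lemma~\ref{window}. We do not know whether every real period has the form $a+b\,\elim(T)$ with $a,b\in\Q$ and a single ring $T$, as $\log2$ does. Nor do we know whether every limit HK multiplicity is a period.
\end{remark}

\begin{thebibliography}{HMV}

\bibitem[Ab]{Ab}
{\em Irrational Hilbert-Kunz multiplicities from abelian surfaces}, preprint, 2026, arXiv:2612.22099.

\bibitem[BPS]{BPS}
M.~\'A. Barja, R.~Pardini and L.~Stoppino, {\em Linear systems on irregular varieties}, J. Inst. Math. Jussieu {\bf 19} (2020).

\bibitem[Br1]{Br1}
H.~Brenner, {\em The rationality of the Hilbert-Kunz multiplicity in graded dimension two}, Math. Ann. {\bf 334} (2006).

\bibitem[Br2]{Br2}
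H.~Brenner, {\em Forcing algebras, syzygy bundles, and tight closure}, arXiv:0901.3051.

\bibitem[Br3]{Br3}
H.~Brenner, {\em Irrational Hilbert-Kunz multiplicities}, arXiv:1305.5873.

\bibitem[BLM]{BLM}
H.~Brenner, J.~Li and C.~Miller, {\em A direct limit for limit Hilbert-Kunz multiplicity for smooth projective curves}, J. Algebra {\bf 372} (2012).

\bibitem[CO]{CO}
S.~Cantat and K.~Oguiso, {\em Birational automorphism groups and the movable cone theorem for Calabi-Yau manifolds of Wehler type via universal Coxeter groups}, Amer. J. Math. {\bf 137} (2015).

\bibitem[CR]{CR}
J.~Castillo-Rey, {\em Limit F-invariants of the simple singularities and the Fermat hypersurfaces}, arXiv:2609.39133.

\bibitem[Cu]{Cu}
S.~D. Cutkosky, {\em Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. {\bf 53} (1986).

\bibitem[DLP]{DLP}
Das, Landsittel and Pham, preprint, 2026. The result is quoted here from the introduction of \cite{Tru}.

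\bibitem[GM]{GM}
I.~Gessel and P.~Monsky, {\em The limit as $p\to\infty$ of the Hilbert-Kunz multiplicity of $\sum x_i^{d_i}$}, arXiv:1007.2004.

\bibitem[HMV]{HMV}
J.~W. Helton, S.~McCullough and V.~Vinnikov, {\em Noncommutative convexity arises from linear matrix inequalities}, J. Funct. Anal. {\bf 240} (2006).

\bibitem[JP]{JP}
Z.~Jiang and G.~Pareschi, {\em Cohomological rank functions on abelian varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 53} (2020).

\bibitem[Ka]{Ka}
M.~Kashiwara, {\em $B$-functions and holonomic systems}, Invent. Math. {\bf 38} (1976).

\bibitem[KZ]{KZ}
M.~Kontsevich and D.~Zagier, {\em Periods}, in Mathematics Unlimited: 2001 and Beyond, Springer, 2001.

\bibitem[KLM]{KLM}
A.~K\"uronya, V.~Lozovanu and C.~Maclean, {\em Volume functions of linear series}, Math. Ann. {\bf 356} (2013).

\bibitem[Mo]{Mo}
P.~Monsky, {\em The Hilbert-Kunz function}, Math. Ann. {\bf 263} (1983).

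\bibitem[Muk]{Muk}
S.~Mukai, {\em Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. {\bf 81} (1981).

\bibitem[Mum]{Mum}
D.~Mumford, {\em Abelian Varieties}, Oxford University Press, 1970.

\bibitem[Sm]{Sm}
I.~Smirnov, {\em On semicontinuity of multiplicities in families}, Doc. Math. {\bf 25} (2020).

\bibitem[Tr]{Tr}
V.~Trivedi, {\em Hilbert-Kunz multiplicity and reduction mod $p$}, Nagoya Math. J. {\bf 185} (2007).

\bibitem[Tru]{Tru}
H.~L. Truong, {\em Monsky's nodal cubic and the arithmetic of Frobenius invariants}, arXiv:2611.30790.

\bibitem[VS]{VS}
J.~Viu-Sos, {\em A semi-canonical reduction for periods of Kontsevich-Zagier}, Int. J. Number Theory {\bf 17} (2021).

\bibitem[Yo]{Yo}
M.~Yoshinaga, {\em Periods and elementary real numbers}, arXiv:0805.0349.

\end{thebibliography}

\end{document}
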